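\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newenvironment{claims}{\begin{enumerate}[itemsep=0pt,label=\textnormal{\textbf{(\alph*)}}]}{\end{enumerate}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE Isometric algebraic spheres and tori\\[1mm] that are not congruent}
\\[3mm]
{\large Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
We show that a closed algebraic surface in Euclidean 3-space is not determined
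by its intrinsic metric. We construct pairs of embedded spheres and pairs of
embedded tori that are nonsingular connected components of real algebraic
surfaces and that are isometric but not congruent. The isometries are given by
rational functions. We also give two polynomial embeddings of the unit sphere
that induce the same metric and have non-congruent images. This answers the
Cohn-Vossen--Berger uniqueness question for algebraic surfaces.
\\[2mm]
{\bf MSC2020:} 53A05, 53C24, 14P05, 14P25
\end{abstract}

\section{Introduction}
\label{sec:intro}

Do the distances measured inside a closed surface in $\R^3$ determine its shape?

For convex surfaces they do. Cohn-Vossen \cite{CV27} proved that isometric
closed analytic surfaces of positive curvature are congruent, and Alexandrov
\cite{Al} extended this to analytic tight surfaces, such as the round torus.
For arbitrary $C^\infty$ surfaces they do not, because a bump on a flat region
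may be replaced by its mirror image. Such surgery is impossible for analytic
surfaces. The uniqueness question for these was emphasized by Berger \cite{Be}
and is called the \emph{Cohn-Vossen--Berger problem} in \cite{BHS}.

Bobenko, Hoffmann and Sageman-Furnas \cite{BHS} solved the analytic problem by
constructing immersed tori that are isometric, have the same mean curvature and
are not congruent. Their construction uses theta functions. Ghomi, Qiu,
Raffaelli and Zhang \cite{GQRZ} showed that Alexandrov's theorem fails for
$C^\infty$ embeddings of positive genus. For the recent state of the related
problem of continuous flexes, see \cite{Sp}.

In this article, we consider the question for algebraic surfaces. As far as we
know, no algebraic pair has been found in any genus, even if self-intersections
are allowed. One cannot obtain such a pair by approximating an analytic one,
since being isometric is a differential equation and approximation destroys it.

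The closest earlier work concerns \emph{infinitesimal bendings} of a surface
$x$, that is, vector fields $v$ with $dx\cdot dv=0$. Cohn-Vossen \cite{CV29}
separated the variables in this equation for surfaces of revolution and found
closed surfaces with non-trivial solutions. The observation that $x+\eps v$ and
$x-\eps v$ are then isometric also goes back to him. Further examples are due
to Rembs \cite{Re} and, in the analytic class, to Trotsenko \cite{Tr}. We use
both ideas of Cohn-Vossen, and we have to overcome three obstacles. Both $x$
and $v$ must be algebraic. The surfaces $x\pm\eps v$ that come from a separated
solution differ by a rotation, so the symmetry must be broken. Finally, no
complex branch of the resulting algebraic surface may pass through the real one.

We call $S\subset\R^3$ an \emph{algebraic sheet} if $S$ is a compact connected
component of the real zero set of an irreducible real polynomial whose gradient
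vanishes nowhere on $S$. Thus $S$ is a closed embedded analytic surface. Two
subsets of $\R^3$ are \emph{congruent} if some Euclidean motion, possibly
orientation reversing, maps one onto the other. We do not require this motion
to be related to a given isometry.

We first state two consequences of our main result, Theorem~\ref{thm:main}.

\begin{corollary}
\label{cor:sheet}
For $g\in\{0,1\}$ there exist algebraic sheets $S_+,S_-\subset\R^3$ of genus $g$
that are isometric and not congruent. The isometry is a rational map that is
regular at every point of $S_+$, and no non-empty open subset of $S_+$ is
congruent to an open subset of $S_-$.
\end{corollary}

\begin{corollary}
\label{cor:poly}
There exist two polynomial maps $\R^3\to\R^3$ of degree $16$ whose restrictions
to the unit sphere are embeddings, induce the same Riemannian metric, and have
non-congruent images.
\end{corollary}

All these surfaces are built from the following data.

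\begin{definition}
\label{def:profile}
A \emph{profile} is one of the three columns of Table~\ref{tab:profile}. It
consists of an affine curve $\Gamma$, an integer $k$, polynomial functions $W$
and $z$ on $\Gamma$, rational functions $\psi$ and $\chi$ on $\Gamma$, and a
number $\delta$. To a profile we associate the complex surface and the map
\[
X:=\{(x_1,x_2,c)\in\C^2\times\Gamma : x_1^2+x_2^2=W(c)\},
\qquad
x:=(x_1,x_2,z)\colon X\to\C^3 .
\]
We put $u:=x_1+ix_2$ and $w:=x_1-ix_2$, and we define the real rational map
$v=(v_1,v_2,v_3)$ on $X$ by
\begin{equation}
\label{eq:v}
\begin{aligned}
v_1+iv_2&=-\psi\,u\,\bigl((k-1)u^k+(k+1)w^k\bigr),\\
v_1-iv_2&=-\psi\,w\,\bigl((k+1)u^k+(k-1)w^k\bigr),\\
v_3&=\chi\,(u^k+w^k).
\end{aligned}
\end{equation}
With $b:=(\delta,2\delta,1)$ and $\eps>0$, we finally let
\[
f_\pm:=x+\eps\,(b\times v\pm v).
\]
\end{definition}

\begin{table}[!ht]
\centering
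\caption{The three profiles. Here $P:=1+t^2$, $\Phi:=t^2(34+34t+7t^2)$ and
$U:=136+340t+91t^2$.}
\label{tab:profile}
\medskip
\renewcommand{\arraystretch}{1.25}
\setlength{\tabcolsep}{5mm}
\begin{tabular}{c|ccc}
 & Profile A & Profile B & Profile C\\\hline
$\Gamma$ & the $t$-line & $8t^2+z^2=17$ & the $t$-line\\
$k$ & $3$ & $4$ & $3$\\
$W$ & $(1-t^2)P^2$ & $68+17t-13t^2$ & $1-t^2$\\
$z$ & $t+t^3/3$ & $z$ & $\int_0^tP^5\,dt$\\
$\psi$ & $P^{-6}$ & $16\,\Phi\,W^{-4}$ & $P^6$\\
$\chi$ & $-8t^3P^{-6}$ & $-z^3\,U\,W^{-4}$ & $-8t^3$\\
$\delta$ & $5$ & $1/100$ & $1$
\end{tabular}
\end{table}

We denote the set of real points of $X$ by $X_\R$.

\begin{theorem}
\label{thm:main}
For each profile and all sufficiently small $\eps>0$, the following holds.
\begin{claims}
\item The maps $f_+$ and $f_-$ embed $X_\R$ into $\R^3$ and induce the same
metric. The surface $X_\R$ is a sphere for Profiles A and C, and a torus for
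Profile B.
\item The images $S_\pm:=f_\pm(X_\R)$ are not congruent.
\item For Profiles A and B, both images are algebraic sheets. The isometry
$f_-\circ f_+^{-1}$ is a rational map that is regular at every point of $S_+$.
\end{claims}
\end{theorem}

\begin{example}
\label{exm:poly}
Identify $\R^3$ with $\C\times\R$. For Profile C, the surface $X_\R$ is the unit
sphere $|u|^2+t^2=1$, and
\[
x=\Bigl(u,\ \int_0^t(1+s^2)^5\,ds\Bigr),
\qquad
v=\Bigl(-(1+t^2)^6\,u\,(2u^3+4\bar u^3),\ -8t^3(u^3+\bar u^3)\Bigr).
\]
\end{example}

\begin{remark}
We do not claim that $S_\pm$ is the whole real zero set of its polynomial, and
we do not compute how small $\eps$ has to be. Our construction starts from
surfaces of revolution, so it leaves the following question open.
\end{remark}

\begin{question}
Do there exist isometric non-congruent algebraic sheets of genus $g\geq 2$?
\end{question}

{\bf Overview.}
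In Section~\ref{sec:model}, we collect the properties of the complex surface
$X$. In Section~\ref{sec:bending}, we verify that $v$ is an infinitesimal
bending and deduce that the two metrics agree. In Section~\ref{sec:congruence},
we exclude congruences by comparing normal displacements. In
Section~\ref{sec:limits}, we follow the complex points of $X$ to infinity and to
the poles of $v$, and show that their images stay away from the real surface.
We combine these results in Section~\ref{sec:pairs}.

\section{Complex model for the surfaces of revolution}
\label{sec:model}

In this section, we describe $X$ at its real points, at infinity and at the
poles of $v$.

The scalar product and the cross product are extended bilinearly to $\C^3$. The
\emph{isotropic coordinates} of $y\in\C^3$ are
\[
(y_u,y_w,y_z):=(y_1+iy_2,\ y_1-iy_2,\ y_3),
\quad\text{so that}\quad
2\,y\cdot y'=y_uy'_w+y_wy'_u+2y_zy'_z .
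\]
The isotropic coordinates of $x$ are $(u,w,z)$, and $uw=W$ on $X$. In particular,
$X$ is irreducible. Let $D\subset\Gamma$ be the set of poles of $\psi$ and $\chi$,
let $X^\circ\subset X$ be the part of $X$ over $\Gamma\setminus D$, and put
$M:=x(X_\R)$.

\begin{lemma}
\label{lem:real}
The set $X_\R$ consists of nonsingular points of $X^\circ$, and $x$ embeds it into
$\R^3$. The surface of revolution $M$ is a non-round sphere for Profiles A and C,
and a torus for Profile B.
\end{lemma}

\begin{proof}
For Profiles A and C, the real points lie over $-1\leq t\leq1$. The function $W$
is positive inside this interval and has simple zeros at its ends. Moreover,
$dz/dt>0$ and $D$ has no real points. The function $W+z^2$ is not constant and
$M$ is symmetric about the origin, so $M$ is not round.

For Profile B, the real points of $\Gamma$ form an ellipse on which $|t|<3/2$, and
hence
\begin{equation}
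\label{eq:Wbound}
13<W<74 .
\end{equation}
Thus $X_\R$ is a torus that consists of nonsingular points of $X^\circ$. On $X$ we
have
\begin{equation}
\label{eq:t}
136\,t=8(x_1^2+x_2^2)-13z^2-323,
\end{equation}
so $x$ is an isomorphism from $X$ onto a quartic surface.
\end{proof}

\begin{lemma}
\label{lem:complex}
Suppose that the profile is A or B.
\begin{claims}
\item The map $x\colon X\to\C^3$ is proper and $x^{-1}(M)=X_\R$.
\item If $c$ tends to infinity in $\Gamma$, then $|W|\to\infty$ and
\[
z=O(|W|^{1/2}),\qquad \psi=O(|W|^{-k/2}),\qquad \chi=O(|W|^{(1-k)/2}).
\]
\item At each point of $D$, the function $W$ vanishes, the value $z_0$ of $z$ is
purely imaginary and non-zero, and $\chi/\psi$ has a finite non-zero value $E$.
For Profile A we have $|z_0|=2/3$ and $|E|=8$. For Profile B we have $|z_0|<9$ and
$|E|<33$.
\end{claims}
\end{lemma}

\begin{proof}
(a) The map $x$ is proper because $z\colon\Gamma\to\C$ is proper. For Profile B,
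the second assertion follows from \eqref{eq:t}. For Profile A, we have
\[
W+9z^2=5P^2-4,\qquad 9z^2=P^3+3P^2-4,\qquad 3z=t\,(P+2).
\]
If a complex point has the same image as a real point, then these identities
show that $P^2$ and $P^3$ agree at the two points. Since $P\geq1$ at the real
point, also $P$ and then $t$ agree.

(b) Compare degrees in Table~\ref{tab:profile}.

(c) For Profile A, we have $D=\{\pm i\}$ and $\chi/\psi=-8t^3$. For Profile B, the
set $D$ lies over the roots $t=(17\pm15\sqrt{17})/26$ of $W$. These satisfy
$3/2<|t|<3.1$. Hence $z_0^2=17-8t^2<0$ and $|z_0|<\sqrt8\,|t|<9$. The polynomials
$W$ and $\Phi$ are coprime. With a prime for $d/dt$, we have
\begin{equation}
\label{eq:B1}
W\Phi'+6W'\Phi=2t\,(2312+5780t+459t^2-2720t^3-728t^4)=2t\,z^2U .
\end{equation}
It follows that $E=-3z_0W'/(16t)$. As $|W'|=15\sqrt{17}<62$ at both roots, we
find that $0<|E|<33$.
\end{proof}

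\section{Rational infinitesimal bendings}
\label{sec:bending}

In this section, we show that $f_+$ and $f_-$ induce the same metric. Products of
differentials are symmetric products. The following lemma is a form of the
separation of variables in \cite{CV29} that involves no square roots.

\begin{lemma}
\label{lem:ode}
The field \eqref{eq:v} satisfies $dx\cdot dv=0$ provided that
\begin{align}
2k\,z'\chi&=2W\psi'+k(k+1)\,W'\psi,\label{eq:ode1}\\
2\,z'\chi'&=(k-1)\,W'\psi'.\label{eq:ode2}
\end{align}
\end{lemma}

\begin{proof}
In isotropic coordinates, $v$ is the sum of
\[
\tilde v:=u^k\,\bigl(-(k-1)\psi u,\ -(k+1)\psi w,\ \chi\bigr)
\]
and the field obtained by exchanging the roles of $u$ and $w$. It therefore
suffices to treat $\tilde v$. Let $\omega:=du/u$, so that $u\,dw=dW-W\omega$. Then
\begin{align*}
2u^{-k}\,dx\cdot d\tilde v
={}&-(k-1)(dW-W\omega)\bigl(d\psi+(k+1)\psi\,\omega\bigr)\\
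&-(k+1)\,\omega\,\bigl(d(W\psi)+(k-1)W\psi\,\omega\bigr)+2\,dz\,(d\chi+k\chi\,\omega)\\
={}&\omega\,\bigl(2k\chi\,dz-2W\,d\psi-k(k+1)\psi\,dW\bigr)
+2\,dz\,d\chi-(k-1)\,dW\,d\psi .
\end{align*}
This vanishes by \eqref{eq:ode1} and \eqref{eq:ode2}.
\end{proof}

\begin{lemma}
\label{lem:solutions}
Each profile satisfies \eqref{eq:ode1} and \eqref{eq:ode2}.
\end{lemma}

\begin{proof}
For Profile A, we have $z'=P$, $W'=2t(1-3t^2)P$ and $\psi'=-12tP^{-7}$. Both sides
of \eqref{eq:ode1} equal $-48t^3P^{-5}$, and both sides of \eqref{eq:ode2} equal
$-48t^2(1-3t^2)P^{-6}$.

For Profile C, both sides of \eqref{eq:ode1} equal $-48t^3P^5$, and both sides of
\eqref{eq:ode2} equal $-48t^2P^5$.

For Profile B, we have $zz'=-8t$. The two sides of \eqref{eq:ode1} are
$64\,t\,z^2U\,W^{-4}$ and $32\,(W\Phi'+6W'\Phi)\,W^{-4}$, and they agree by
\eqref{eq:B1}. Furthermore,
\[
t\,(z^2U'-24tU)=t\,(5780-170t-10880t^2-3640t^3)=5W'\Phi' .
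\]
Together with \eqref{eq:B1}, this gives
\begin{align*}
W^5z'\chi'
&=8t\,\bigl(W(z^2U'-24tU)-4z^2UW'\bigr)\\
&=8W'\bigl(5W\Phi'-2(W\Phi'+6W'\Phi)\bigr)
=24\,W'(W\Phi'-4W'\Phi)=\tfrac32\,W^5W'\psi' ,
\end{align*}
which is \eqref{eq:ode2}.
\end{proof}

\begin{proposition}
\label{prp:metric}
For each profile and all $\eps$, we have $df_+\cdot df_+=df_-\cdot df_-$.
\end{proposition}

\begin{proof}
The difference of the two quadratic forms is
$4\eps\,(dx+\eps\,b\times dv)\cdot dv$. We have $(b\times dv)\cdot dv=0$, and
$dx\cdot dv=0$ by Lemmas~\ref{lem:ode} and~\ref{lem:solutions}.
\end{proof}

\section{Congruences and normal displacements}
\label{sec:congruence}

In this section, we show that the term $b\times v$ prevents $S_+$ and $S_-$ from
being congruent. A \emph{Killing field} is an infinitesimal motion of $\R^3$. For a
motion $g$ that preserves $M$ and a vector field $y$ along $M$, we write
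$g_*y:=dg\circ y\circ g^{-1}$.

\begin{lemma}
\label{lem:first}
Let $M\subset\R^3$ be a closed smooth surface with unit normal $n$ and symmetry
group $G$, and let $y_\pm$ be smooth vector fields along $M$. Suppose that the
surfaces $M^\pm_\eps:=\{p+\eps y_\pm(p):p\in M\}$ are congruent for a sequence of
positive $\eps\to0$. Then there exist $g\in G$ and a Killing field $K$ such that
\[
y_+\cdot n=(g_*y_-+K)\cdot n\quad\text{on }M .
\]
\end{lemma}

\begin{proof}
Let $g_\eps$ be a motion with $g_\eps(M_\eps^-)=M_\eps^+$. After passing to a
subsequence, $g_\eps$ converges to some $g\in G$. The Lie algebra of $G$ consists
of the Killing fields with $K\cdot n=0$ on $M$. Let $\mathfrak m$ be a complement
of it, so that $\|K\|:=\max_M|K\cdot n|$ is a norm on $\mathfrak m$. We may write
$g_\eps=\exp(K_\eps)\,h_\eps$, where $K_\eps\to0$ in $\mathfrak m$ and
$h_\eps\to g$ in $G$. Put $s:=\eps+\|K_\eps\|$.

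For each $p\in M$ there exists $q\in M$ such that
\[
\exp(K_\eps)\bigl(p+\eps\,(h_{\eps*}y_-)(p)\bigr)=q+\eps\,y_+(q),
\]
and thus $|p-q|=O(s)$. We apply the signed distance from $M$ to both sides and
obtain
\[
(K_\eps+\eps\,h_{\eps*}y_--\eps\,y_+)\cdot n=O(s^2)
\]
uniformly on $M$. Hence $\|K_\eps\|=O(\eps)$. We divide by $\eps$ and pass to a
subsequence along which $K_\eps/\eps$ converges.
\end{proof}

From now on, let $\beta:=b_1+ib_2=\delta(1+2i)$. The quotient
$\beta/\bar\beta=(-3+4i)/5$ is not an algebraic integer, and therefore
\begin{equation}
\label{eq:root}
\beta/\bar\beta\ \text{ is not a root of unity.}
\end{equation}

\begin{proposition}
\label{prp:congruent}
For each profile and all sufficiently small $\eps>0$, the sets $f_+(X_\R)$ and
$f_-(X_\R)$ are not congruent.
\end{proposition}

\begin{proof}
We identify $X_\R$ with $M$ and write $u=re^{i\theta}$. Let $(e_r,e_\theta,e_3)$
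be the cylindrical frame. With $\varphi:=2r^{k+1}\psi$ and $\rho:=2r^k\chi$,
formula \eqref{eq:v} becomes
\[
v=-k\varphi\cos k\theta\;e_r+\varphi\sin k\theta\;e_\theta+\rho\cos k\theta\;e_3 .
\]
On a dense open subset of $M$, the vector $\nu:=z'e_r-r'e_3$ is a non-zero normal.
Let $\xi:=\varphi z'$ and $\eta:=k\varphi z'+\rho r'$. Then
\begin{equation}
\label{eq:normal}
\begin{aligned}
v\cdot\nu&=-\eta\cos k\theta,\\
v\times\nu&=-\varphi r'\sin k\theta\;e_r+(\rho z'-k\varphi r')\cos k\theta\;e_\theta
-\xi\sin k\theta\;e_3 .
\end{aligned}
\end{equation}
The forms $W\psi\,dz$ and $\chi\,dW$ are non-zero, and exactly one of them
vanishes at $t=0$. They are thus linearly independent, and so are $\xi$ and $\eta$.

The symmetry group $G$ of $M$ fixes the centroid, which is the origin. Since $M$
is not a round sphere, the identity component of $G$ is $SO(2)$, and so $G$
preserves the axis. The field $v$ is invariant under the reflections
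$\theta\mapsto-\theta$ and $z\mapsto-z$. Hence each $g\in G$ acts on the angle by
$\theta\mapsto\alpha\pm\theta$ for some $\alpha$, and $g_*v$ arises from $v$ by
replacing $k\theta$ with $k(\theta-\alpha)$. Moreover,
\[
g_*(b\times v)=\tilde b\times g_*v,\quad\text{where}\quad \tilde b:=\det(g)\,g(b).
\]
If $g$ acts by $\theta\mapsto\alpha+\theta$, then $\tilde b_3=1$. If $g$ acts by
$\theta\mapsto\alpha-\theta$, then $\tilde b_3=-1$ and
$\tilde b_1+i\tilde b_2=\pm e^{i\alpha}\bar\beta$.

Suppose that the assertion is false. By Lemma~\ref{lem:first} with
$y_\pm=b\times v\pm v$, there exist $g\in G$ and a Killing field $K$ such that
\begin{equation}
\label{eq:compare}
b\cdot(v\times\nu)+v\cdot\nu=\tilde b\cdot(g_*v\times\nu)-g_*v\cdot\nu+K\cdot\nu .
\end{equation}
We compare frequencies in $\theta$. The function $K\cdot\nu$ has frequencies at
most $1$. By \eqref{eq:normal}, the horizontal parts of $b$ and $\tilde b$
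contribute only the frequencies $k\pm1\geq2$. The terms of frequency $k$ give
\[
\eta\cos k\theta+\xi\sin k\theta
=-\eta\cos k(\theta-\alpha)+\tilde b_3\,\xi\sin k(\theta-\alpha).
\]
As $\xi$ and $\eta$ are independent, we find that $e^{ik\alpha}=-1$ and
$\tilde b_3=-1$. In particular, $g_*v=-v$ and $b+\tilde b$ is horizontal. The
frequencies $k\pm1$ in \eqref{eq:compare} now give
$(b+\tilde b)\cdot(v\times\nu)=0$. By \eqref{eq:normal}, we have
$(b+\tilde b)\cdot e_r=0$ whenever $\cos k\theta=0$, and hence $b+\tilde b=0$. We
conclude that $\beta/\bar\beta=\mp e^{i\alpha}$ is a root of unity, which
contradicts \eqref{eq:root}.
\end{proof}

\section{Nonsingularity via complex limits}
\label{sec:limits}

The image of a rational embedding need not be an algebraic sheet, since non-real
points may be mapped onto it. This can happen for arbitrarily small $\eps$, as $v$
is unbounded on $X^\circ$. In this section, we show that our choice of $b$ rules
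it out.

We assume that the profile is A or B. We fix a sign $\sigma=\pm1$ and write
\[
f^\eps:=x+Q(\eps v),\quad\text{where}\quad Q(y):=b\times y+\sigma y .
\]
The real linear map $Q$ is invertible. With $\kappa:=\sigma+i$ and $y:=\eps v$, the
isotropic coordinates of $f^\eps$ are
\begin{equation}
\label{eq:f}
\begin{aligned}
f^\eps_u&=u+\kappa\,y_u-i\beta\,y_z,\\
f^\eps_w&=w+\bar\kappa\,y_w+i\bar\beta\,y_z,\\
f^\eps_z&=z+\sigma\,y_z+\tfrac i2\,(\beta\,y_w-\bar\beta\,y_u).
\end{aligned}
\end{equation}

\begin{lemma}
\label{lem:limit}
Suppose that $\eps_j\to0$ and $p_j\in X^\circ$ are such that $f^{\eps_j}(p_j)$
converges to a point $m\in M$. Then a subsequence of $(p_j)$ converges to a point
of $X_\R$.
\end{lemma}

\begin{proof}
We drop the index $j$ and pass to subsequences without mention. If $y\to0$, then
$x\to m$ and we are done by Lemma~\ref{lem:complex}(a). This covers the case
$u=w=0$. After complex conjugation of the sequence, if necessary, we may thus
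assume that $u\neq0$, $|w|\leq|u|$ and $w/u\to\lambda$. We see from \eqref{eq:v} that
\begin{equation}
\label{eq:small}
y_w=o(y_u)\quad\text{if }\lambda=0 .
\end{equation}

{\bf Claim 1.} \emph{The sequence $(p_j)$ is bounded.}

Otherwise $|u|\to\infty$, since $x$ is proper and $z=O(1+|uw|^{1/2})$ by
Lemma~\ref{lem:complex}(b).

If $\lambda\neq0$, then $|W|=|uw|$ is comparable to $|u|^2$. Lemma~\ref{lem:complex}(b)
gives $v=O(u)$ and thus $y=o(u)$. So $f^\eps_u$ is unbounded, which is a
contradiction.

If $\lambda=0$, then $w$ and $z$ are $o(u)$. We have $y=Q^{-1}(f^\eps-x)=O(u)$, and
so $y_w=o(u)$ by \eqref{eq:small}. As $\beta\neq0$, the second line of \eqref{eq:f}
gives $y_z=o(u)$, and then the third line gives $y_u=o(u)$. Again $f^\eps_u$ is
unbounded. This proves Claim~1.

By Claim~1, we may assume that $p_j$ converges in $X$. Let $(u_0,w_0,z_0)$ be the
limit of $(u,w,z)$. The vector $y=Q^{-1}(f^\eps-x)$ converges to some $Y\in\C^3$.
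If the limit of $p_j$ lies in $X^\circ$, then $Y=0$ and we are done. We therefore
suppose that it lies over $D$, and we derive a contradiction. By
Lemma~\ref{lem:complex}(c), we have $u_0w_0=0$ and hence $w_0=0$. With
$a:=\eps\psi u^k$ and $\tilde a:=\eps\psi w^k$, formula \eqref{eq:v} reads
\begin{equation}
\label{eq:y}
\begin{aligned}
y_u&=-k\,u\,(a+\tilde a)+u\,(a-\tilde a),\\
y_w&=-k\,w\,(a+\tilde a)-w\,(a-\tilde a),\\
y_z&=(\chi/\psi)\,(a+\tilde a).
\end{aligned}
\end{equation}
Since $\chi/\psi\to E\neq0$, the sum $a+\tilde a$ converges.

First, we suppose that $\lambda\neq0$. Then $u_0=0$, and \eqref{eq:y} gives
$Y_w=-\lambda Y_u$. If $\lambda^k\neq-1$, then $a$ and $\tilde a$ are bounded and
thus $Y_u=Y_w=0$. In either case, $Y$ lies in a plane
\[
\Pi=\{y\in\C^3 : y_w=\mu\,y_u\}
\]
where $\mu$ is a root of unity. As $|\mu|=1$, this plane is invariant under complex
conjugation, so it contains the imaginary part of $Y$. Now
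$Y=Q^{-1}(m)-z_0\,Q^{-1}(e_3)$, where $m$ is real and $z_0\neq0$ is purely
imaginary. Hence $\Pi$ contains the real vector $q:=Q^{-1}(e_3)$. The first
isotropic coordinate of $Q(q)=e_3$ gives $\kappa\,q_u=i\beta\,q_z$. Since $q$ is
real and non-zero, both $q_u$ and $q_z$ are non-zero, and
\[
\mu=\frac{\overline{q_u}}{q_u}=-\frac{\bar\beta}{\beta}\cdot\frac{\kappa}{\bar\kappa}.
\]
We have $\kappa/\bar\kappa=\pm i$, so this contradicts \eqref{eq:root}.

Next, we suppose that $\lambda=0$. Then $\tilde a=o(a)$, and \eqref{eq:y} gives
\[
Y_w=0\qquad\text{and}\qquad E\,Y_u=-(k-1)\,u_0Y_z .
\]
In the limit, \eqref{eq:f} becomes
\[
u_0=m_u-\kappa Y_u+i\beta Y_z,\qquad
i\bar\beta\,Y_z=m_w,\qquad
i\bar\beta\,Y_u=-2\,(m_z-z_0-\sigma Y_z).
\]
We eliminate $u_0$ and $Y_u$ and obtain
\[
2\,(m_z-z_0-\sigma Y_z)\bigl(E-(k-1)\kappa Y_z\bigr)=(k-1)\,m_w\,(m_u+i\beta Y_z).
\]
Let $r:=|m_u|=|m_w|$ be the distance from $m$ to the axis. Then $|Y_z|=r/|\beta|$ and
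\begin{equation}
\label{eq:ineq}
|m_z-z_0-\sigma Y_z|\cdot|E-(k-1)\kappa Y_z|\leq(k-1)\,r^2 .
\end{equation}
We now insert the values from Lemma~\ref{lem:complex}(c).

For Profile A, we have $r^2\leq32/27$ and $|\beta|^2=125$, so $|Y_z|<1/10$. As
$|m_z-z_0|\geq2/3$ and $|E|=8$, the left side of \eqref{eq:ineq} exceeds
$\frac12\cdot7$. The right side is less than $3$.

For Profile B, we have $13<r^2<74$ by \eqref{eq:Wbound} and $|\beta|=\sqrt5/100$,
so $|Y_z|>100$. As $|m_z-z_0|<14$ and $|E|<33$, the left side of \eqref{eq:ineq}
exceeds $86\cdot367$. The right side is less than $222$.

In both cases we have a contradiction.
\end{proof}

\begin{proposition}
\label{prp:sheet}
For all sufficiently small $\eps>0$, the set $S:=f^\eps(X_\R)$ is an algebraic
sheet. The map $f^\eps$ is birational onto the Zariski closure of its image, and
its inverse is regular at every point of $S$.
\end{proposition}

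\begin{proof}
By Lemma~\ref{lem:real}, the map $x$ is a holomorphic embedding near the compact
set $X_\R$. We choose an open neighborhood $\cU$ of $X_\R$ that is invariant under
complex conjugation and relatively compact in the nonsingular part of $X^\circ$,
and such that $x$ is an embedding near $\overline\cU$. For small $\eps$, the map
$f^\eps$ is an injective immersion on $\overline\cU$.

By Lemma~\ref{lem:limit}, there exists an open neighborhood $\cN\subset\C^3$ of $M$
such that
\[
(f^\eps)^{-1}(\cN)\subset\cU
\]
for all small $\eps$. Indeed, otherwise we could choose $\eps_j\to0$ and
$p_j\in X^\circ\setminus\cU$ such that $f^{\eps_j}(p_j)$ converges to a point of
$M$. For small $\eps$, we also have $S\subset\cN$.

Let $Z\subset\C^3$ be the Zariski closure of $f^\eps(X^\circ)$. It is an
irreducible surface that is invariant under conjugation, and thus the zero set of
an irreducible real polynomial $F$. The set $f^\eps(X^\circ)$ is constructible, so
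$Z$ is also its Euclidean closure. It follows that
\[
Z\cap\cN=f^\eps(\overline\cU)\cap\cN=f^\eps(\cU)\cap\cN .
\]
This is a complex submanifold of $\cN$. Since $F$ is reduced, its gradient vanishes
nowhere on $Z\cap\cN$. If $p\in\cU$ and $f^\eps(p)$ is real, then
$f^\eps(\bar p)=f^\eps(p)$ and thus $p$ is real. Hence $Z\cap\cN\cap\R^3=S$. The
compact connected set $S$ is therefore a connected component of $Z\cap\R^3$, and
so it is an algebraic sheet.

The map $f^\eps$ is one-to-one over the non-empty open subset $Z\cap\cN$ of $Z$, so
it is birational. Its inverse is holomorphic on $Z\cap\cN$. A rational function
that is holomorphic at a nonsingular point is regular there, which proves the last
assertion.
\end{proof}

\section{Isometric pairs}
\label{sec:pairs}

In this section, we assemble the proofs of the results in Section~\ref{sec:intro}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
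By Lemma~\ref{lem:real}, the surface $X_\R$ has the asserted topological type, $x$
embeds it, and $v$ is smooth on it. Embeddings of a compact manifold form an open
set in the $C^1$ topology, so $f_+$ and $f_-$ are embeddings for small $\eps$. They
induce the same metric by Proposition~\ref{prp:metric}. This proves~(a).
Assertion~(b) is Proposition~\ref{prp:congruent}, and Assertion~(c) follows from
Proposition~\ref{prp:sheet} applied to both signs.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sheet}]
We apply Theorem~\ref{thm:main} to Profile A if $g=0$ and to Profile B if $g=1$.
Two connected closed embedded analytic surfaces that share a non-empty open subset
are equal. Hence a congruence between open subsets of $S_+$ and $S_-$ would map
$S_+$ onto $S_-$, which Theorem~\ref{thm:main}(b) excludes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
We apply Theorem~\ref{thm:main}(a) and~(b) to Profile C. By
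Example~\ref{exm:poly}, the surface $X_\R$ is the unit sphere, and $f_\pm$ are
polynomial maps of degree $16$.
\end{proof}

\end{document}
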